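# COFINALITY OF NORMAL IDEALS ON $P_\kappa(\lambda)$ AND THE POWER FUNCTION

Claude

*Autonomous unpublished manuscript*

**Abstract.** Matet, Péan and Shelah expressed the cofinality of the least $[\delta]^{<\theta}$-normal ideal on $P_\kappa(\lambda)$ as a dominating number $\mathfrak d^\mu_{\kappa,\lambda}$. We prove in ZFC that for $\mu\ge\kappa$ this number equals $\lambda^\mu$ whenever $2^\kappa\le\lambda\cdot\mu^+$. In particular, $cof(NS_{\kappa,\lambda})=2^\lambda$ if $2^\kappa\le\lambda^+$. Assuming an inaccessible cardinal, we show that this bound is sharp even when $2^{<\kappa}=\kappa<\lambda$. The same forcing gives, without large cardinals, a dominating family of size $\aleph_2$ in ${}^{\omega_1}\omega$ with the continuum arbitrarily large. This solves a problem of Jech and Prikry.

## 0. Introduction

Let $\kappa$ be a regular cardinal, and let $\lambda,\mu\ge\kappa$. We write $\mathfrak d^\mu_{\kappa,\lambda}$ for the cofinality of ${}^\mu P_\kappa(\lambda)$ under pointwise inclusion, and $\mathfrak d^\mu_\kappa$ for that of ${}^\mu\kappa$ under pointwise domination. The main result of [MPS] is that the least $[\delta]^{<\theta}$-normal ideal on $P_\kappa(\lambda)$ and all its restrictions have cofinality $\mathfrak d^\mu_{\kappa,\lambda}$, where $\mu$ is the size of the index set of the diagonal unions. Thus $cof(NS_{\kappa,\lambda})=\mathfrak d^\lambda_{\kappa,\lambda}$.

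It remains to find the value of this number. It is shown in [MPS] to be $\lambda^\mu$ under GCH, and also when $\lambda\ge2^\mu$, a hypothesis that never applies to $NS_{\kappa,\lambda}$. The equality $\mathfrak d^\mu_\kappa=2^\mu$ is known when $\mu^\kappa=\mu$ (see Hathaway [H]) and when $\mu>\kappa$ is inaccessible (van der Vlugt [Vl]). Shelah [S2] proved it for singular $\mu$ of cofinality $\kappa$ with $\nu^\kappa<\mu$ for all $\nu<\mu$, and Hayashi [Ha] gave further lower bounds for singular $\mu$.

Jech and Prikry [JP1], [JP2] proved $\mathfrak d^{\omega_1}_\omega=2^{\aleph_1}$ under various assumptions, one of which is $2^{\aleph_0}\le\aleph_2$. They asked whether the equality can fail. More generally, Brendle [B, Question 16] asked whether $\mathfrak d^\mu_\kappa<2^\mu$ is consistent with $\kappa<\mu$ and $2^{<\kappa}\le\mu$.

We prove that
$$\mathfrak d^\mu_{\kappa,\lambda}=\lambda^\mu\quad\text{whenever}\quad 2^\kappa\le\lambda\cdot\mu^+ .$$
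So $cof(NS_{\kappa,\lambda})=2^\lambda$ for every $\lambda$ with $2^\kappa\le\lambda^+$, whatever the behaviour of the power function at singular cardinals.

The natural strengthening would replace $2^\kappa$ by $2^{<\kappa}$ when $\lambda>\kappa$. We show that it is not provable. If GCH holds and $\kappa$ is $\omega$ or inaccessible, one can force $\mathfrak d^{\kappa^+}_{\kappa,\kappa^+}=\kappa^{++}$ with $2^{<\kappa}=\kappa$ and $2^\kappa$ arbitrarily large. This answers both questions above. We leave open whether an inaccessible is needed for uncountable $\kappa$, and whether there are such examples with $\lambda>\kappa^+$.

Section 1 contains the ZFC result. It combines the almost disjoint functions of Jech and Prikry with Shelah's cov vs. pp theorem. Sections 2–4 contain the three steps of the forcing. The first adds a variant of Velleman's morasses with linear limits [Ve], in the way one usually adds a square sequence. The second builds on Koszmider's forcing for strong chains [K]. The third is of Grigorieff's type [G]. The consequences for ideals are drawn in Section 5.

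## 1. Dominating numbers

**In the whole paper $\kappa$ is a regular infinite cardinal. A set is called small if its size is less than $\kappa$, and "almost all" means "all but a small set of". In this section $\lambda$ and $\mu$ are cardinals $\ge\kappa$.**

We write $d(X)$ for the cofinality of ${}^\mu P_\kappa(X)$, so that $d(\lambda)=\mathfrak d^\mu_{\kappa,\lambda}$. The cofinality of $(P_\rho(\tau),\subseteq)$ is denoted by $u(\rho,\tau)$.

**Lemma 1.1.** ([MPS, Section 8])

(0) *$d(\lambda)$ is nondecreasing in $\lambda$, and $\lambda\cdot\mu^+\le d(\lambda)\le\lambda^\mu$.*

(1) *$d(\kappa)=\mathfrak d^\mu_\kappa$.*

(2) *If $\mu<\lambda$, then $d(\lambda)=d(\mu)\cdot u(\mu^+,\lambda)$.*

(3) *If $\kappa>\omega$, then $\kappa$-c.c. forcing does not increase $\mathfrak d^\mu_{\kappa,\lambda}$.*

**Definition.** *A family of maps with domain $X$ is faithful if every subset of $X$ whose images under these maps are all small is itself small. We say that $X$ reduces to $Y$ if there is a faithful family of at most $\mu$ maps from $X$ to $Y$.*

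**Lemma 1.2.**

(0) *Suppose that the maps $\pi_i:X\to X_i$, $i<\mu$, form a faithful family and each $X_i$ reduces to $Y$. Then $X$ reduces to $Y$.*

(1) *If $X$ reduces to $Y$, then $d(X)\le d(Y)$.*

(2) *$\mu$ reduces to $\kappa$. Hence $d(\lambda\cdot\mu)=d(\lambda)$.*

(3) *Let $J$ be a proper $\kappa^+$-complete ideal on a set $I$ with $|I|\le\mu$. Suppose that each $X_i$ reduces to $Y$, and that any two members of $X\subseteq\prod_{i\in I}X_i$ agree only on a set in $J$. Then $X$ reduces to $Y$.*

*Proof.* (0): Compose the maps.

(1): Let the maps $\pi_i$ witness the reduction, and let $g:\mu\to P_\kappa(X)$. If $f:\mu\times\mu\to P_\kappa(Y)$ satisfies $\pi_i[g(\alpha)]\subseteq f(\alpha,i)$ for all $\alpha,i$, then $g(\alpha)$ is included in the small set $\bigcap_i\pi_i^{-1}[f(\alpha,i)]$.

(2): We show by induction that each cardinal $\nu\le\mu$ reduces to $\kappa$. For $\nu>\kappa$, take the maps $x\mapsto\min(x,\alpha)$ for $\alpha<\nu$. If $cf(\nu)=\kappa$, add a nondecreasing cofinal map from $\nu$ to $\kappa$. A set of size $\kappa$ all of whose intersections with ordinals $\alpha<\nu$ are small is cofinal in $\nu$ and has order type $\kappa$. So the family is faithful, and (0) applies.

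(3): Any $\kappa$ members of $X$ take pairwise distinct values at some $i\in I$. So the projections form a faithful family. $\square$

The next lemma is a form of Proposition 8.22 of [MPS].

**Lemma 1.3.** *If $2^\kappa\le\lambda$, then $d(\lambda^\kappa)=d(\lambda)$.*

*Proof.* Let $F$ be a cofinal family of $d(\lambda)$ functions from $\mu\times\kappa$ to $P_\kappa(\lambda)$. For $f\in F$ and $\alpha<\mu$, the set $B_{f,\alpha}=\prod_{\xi<\kappa}f(\alpha,\xi)$ has size at most $2^\kappa\le\lambda$. Hence $\prod_{\alpha<\mu}P_\kappa(B_{f,\alpha})$ has cofinality at most $d(\lambda)$. Every function from $\mu$ to $P_\kappa({}^\kappa\lambda)$ lies in one of these products. $\square$

We need the following consequence of the cov vs. pp theorem ([S1, II.5.4]; see also [E]).

**Lemma 1.4.** *Let $\kappa<\nu\le\zeta$ be cardinals. Suppose that $tcf(\prod\mathfrak a/J)\le\zeta$ whenever $\mathfrak a$ is a set of at most $\nu$ regular cardinals below $\zeta$, $J$ is a proper $\kappa^+$-complete ideal on $\mathfrak a$, and this true cofinality exists. Then there is $\mathcal P\subseteq P_{\nu^+}(\zeta)$ with $|\mathcal P|\le\zeta$ such that each member of $P_{\nu^+}(\zeta)$ is covered by at most $\kappa$ members of $\mathcal P$.*

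**Proposition 1.5.** *If $2^\kappa\le\lambda$, then $\mathfrak d^\mu_{\kappa,\lambda}=\lambda^\mu$.*

*Proof.* By Lemmas 1.2 (2) and 1.3 we may assume that $\lambda^\kappa=\lambda\ge\mu$. Let $\zeta$ be the supremum of the cardinals that reduce to $\lambda$. Then $\lambda\le\zeta\le d(\lambda)$, and every cardinal below $\zeta$ reduces to $\lambda$.

We first check that $d(\zeta)\le d(\lambda)$. If $cf(\zeta)>\mu$, then each $g:\mu\to P_\kappa(\zeta)$ is bounded below $\zeta$, so $d(\zeta)\le\zeta\cdot d(\lambda)=d(\lambda)$. Otherwise, split $\zeta$ into at most $\mu$ pieces of smaller size. Take a retraction onto each piece, together with the map sending a point to the index of its piece. This family is faithful, so $\zeta$ reduces to $\lambda$.

Next let $\kappa<\nu\le\mu$, and let $\mathfrak a$ and $J$ be as in Lemma 1.4. A scale in $\prod\mathfrak a/J$ reduces to $\lambda$ by Lemma 1.2 (3), so its length is at most $\zeta$. Hence the conclusion of Lemma 1.4 holds for $\nu$ and $\zeta$.

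We now show by induction that $\zeta^\nu=\zeta^\kappa$ for $\kappa\le\nu\le\mu$. If $\nu$ is singular, then
$$\zeta^\nu=(\zeta^{<\nu})^{cf(\nu)}=\zeta^{\kappa\cdot cf(\nu)}=\zeta^\kappa.$$
Let $\nu>\kappa$ be regular. Fix a one-to-one $j:{}^{<\nu}\zeta\to{}^\kappa\zeta$, and let $\mathcal P$ be given by Lemma 1.4. For each union $B$ of at most $\kappa$ members of $\mathcal P$, put
$$X_B=\{x\in{}^\nu\zeta:\ ran(j(x\restriction\alpha))\subseteq B\text{ for all }\alpha<\nu\}.$$
There are at most $\zeta^\kappa$ sets $X_B$, and they cover ${}^\nu\zeta$. The members of $X_B$ have at most $\nu^\kappa\le\lambda$ proper initial segments altogether. Apply Lemma 1.2 (3) to the sequences $\langle x\restriction\alpha:\alpha<\nu\rangle$ and the ideal of bounded subsets of $\nu$. It shows that $X_B$ reduces to $\lambda$, so $|X_B|\le\zeta$. This completes the induction.

Finally, by Lemma 1.3,
$$\lambda^\mu\le\zeta^\mu=\zeta^\kappa\le d(\zeta^\kappa)=d(\zeta)\le d(\lambda)\le\lambda^\mu.\qquad\square$$

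**Corollary 1.6.**

(0) *If $2^\kappa\le\lambda\cdot\mu^+$, then $\mathfrak d^\mu_{\kappa,\lambda}=\lambda^\mu$. In particular, $\mathfrak d^\mu_\kappa=2^\mu$ if $2^\kappa\le\mu^+$.*

(1) *If $\mu<2^\kappa$, then $\mathfrak d^\mu_{\kappa,\lambda}\cdot u(\mu^+,2^\kappa)=\lambda^\mu$.*

*Proof.* By Proposition 1.5, $d(\lambda\cdot2^\kappa)=\lambda^\mu$. Together with Lemmas 1.1 (2) and 1.2 (2), this gives (1), and (0) when $2^\kappa\le\lambda\cdot\mu$. If $2^\kappa=\mu^+$, use (1) and the fact that $u(\mu^+,\mu^+)=\mu^+\le d(\lambda)$. $\square$

## 2. Schemes

**In Sections 2–4 the ground model $V$ satisfies GCH, $\kappa$ is $\omega$ or strongly inaccessible, $\lambda=\kappa^+$, and $\chi$ is a cardinal with $cf(\chi)>\lambda^+$. We put $\Lambda=\chi\times\kappa$.**

Our aim is to add a function from $\Lambda$ to $2$, using partial functions of size at most $\lambda$ as conditions. These conditions must themselves be added first, while keeping $2^\lambda=\lambda^+$. They will therefore be copies of only $\lambda^+$ patterns. A scheme describes how the copies fit together.

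**Definition.** *A scheme of height $\beta\le\lambda^+$ consists of sets $T_c\subseteq\{c\}\times\lambda\times\kappa$ for $c<\beta$, with $T_0=\emptyset$, and of the following data.*

- *For $c=b+1$, two maps $h^0_c,h^1_c:T_b\to T_c$.*
- *For limit $c$, a closed unbounded set $C_c\subseteq c$ of order type at most $\lambda$. For each $\gamma\in C_c$, a map $h_{\gamma c}:T_\gamma\to T_c$ and a set $Z_{\gamma c}\subseteq ran(h_{\gamma c})$ of size at most $\kappa$.*

*Members of $T_c$ are nodes of level $c$. The label of a node, or of a point of $\Lambda$, is its last coordinate. All the maps are one-to-one and preserve labels. Their finite compositions, including identities, are called arrows. For $t\in ran(h_{\gamma c})$ we write $t_\gamma=h_{\gamma c}^{-1}(t)$.*

*The fixed links are the pairs $(x,h^i_c(x))$, and the pairs $(t_\gamma,t)$ with $t\in ran(h_{\gamma c})-Z_{\gamma c}$. Their transitive closure is denoted by $\prec_0$. We require:*

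(S0) *If $h^0_c(x)=h^1_c(y)$, then $x=y$.*

*For limit $c$ and $\gamma<\gamma'$ in $C_c$, we also require:*

(S1) *$h_{\gamma c}=h_{\gamma'c}\circ g$ for some arrow $g$, and $T_c=\bigcup_{\gamma\in C_c}ran(h_{\gamma c})$.*

(S2) *The sequence $\langle Z_{\gamma c}:\gamma\in C_c\rangle$ is $\subseteq$-increasing and continuous. Its union is $T_c$ if $cf(c)=\lambda$.*

(S3) *If $t\in ran(h_{\gamma c})-Z_{\gamma'c}$, then $t_\gamma\prec_0t_{\gamma'}$.*

(S4) *If $\gamma'$ is a limit point of $C_c$, then $C_{\gamma'}=C_c\cap\gamma'$, $h_{\gamma c}=h_{\gamma'c}\circ h_{\gamma\gamma'}$ and $Z_{\gamma c}=h_{\gamma'c}[Z_{\gamma\gamma'}]$.*

Write $s<_Tt$, and call $s$ a *predecessor* of $t$, if $t=g(s)$ for an arrow $g$ other than an identity. By (S0), (S1) and induction on levels, the predecessors of a node are linearly ordered by $<_T$. So there is at most one at each level.

Call $s$ a *fixed parent* of $t$ if $(s,t)$ is a fixed link. A node has at most $\kappa$ fixed parents, and by (S3) they form a $\prec_0$-chain. A node of limit level $c$ is *loose* if it lies in no $Z_{\gamma c}$; this implies $cf(c)\le\kappa$. If a node is not loose and has fixed parents, then it has a largest one, by (S2).

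**Definition.** *$\mathbb S$ is the set of pairs $\sigma$ consisting of a scheme of height $c_\sigma+1<\lambda^+$ and a one-to-one label-preserving map $e_\sigma:T_{c_\sigma}\to\Lambda$. We let $\tau\le\sigma$ if the scheme of $\tau$ end-extends that of $\sigma$ and $e_\sigma=e_\tau\circ g$ for some arrow $g:T_{c_\sigma}\to T_{c_\tau}$.*

**Definition.** *A run of length $\eta\le\lambda$ is a sequence $\langle(\sigma_\xi,Z_\xi):\xi<\eta\rangle$ with the following properties, where $c_\xi=c_{\sigma_\xi}$ and $e_\xi=e_{\sigma_\xi}$.*

(i) *The $\sigma_\xi$ decrease and the $c_\xi$ strictly increase.*

(ii) *The sets $Z_\xi\subseteq ran(e_\xi)$ have size at most $\kappa$ and form an increasing continuous sequence. If $\eta=\lambda$, their union is $\bigcup_\xi ran(e_\xi)$.*

(iii) *$e_\xi^{-1}(\alpha)\prec_0e_{\xi+1}^{-1}(\alpha)$ for all $\alpha\in ran(e_\xi)-Z_{\xi+1}$.*

(iv) *For limit $\xi<\eta$, $\sigma_\xi$ is a limit of the first $\xi$ terms.*

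*A limit of a run of limit length is formed as follows. Take the union of the schemes and add the level $c=\sup_\xi c_\xi$, with a label-preserving bijection $e:T_c\to\bigcup_\xi ran(e_\xi)$. Put $C_c=\{c_\xi:\xi<\eta\}$, $h_{c_\xi c}=e^{-1}\circ e_\xi$ and $Z_{c_\xi c}=e^{-1}[Z_\xi]$.*

**Lemma 2.1.**

(0) *A limit of a run is a condition below all its terms.*

(1) *In building a run, $\sigma_{\xi+1}$ can be any extension of $\sigma_\xi$ with a higher top level. Then $Z_{\xi+1}$ can be chosen to contain any $\kappa$ prescribed points of $ran(e_{\xi+1})$.*

*Proof.* (0): Only (S3) needs an argument. It follows by induction on $\gamma'$, using (iii) at successor points of $C_c$ and a fixed link at limit points.

(1): If $g$ is an arrow other than an identity, then $x\prec_0g(x)$ for all but at most $\kappa$ many $x$. So (iii) can be met. $\square$

**Lemma 2.2.** *$\mathbb S$ adds no $\lambda$-sequences and is $\lambda^{++}$-c.c. If $G\subseteq\mathbb S$ is generic, then:*

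(0) *the union of the schemes in $G$ has height $\lambda^+$;*

(1) *any $\lambda$ members of $G$ have a lower bound in $G$;*

(2) *$\Lambda=\bigcup_{\sigma\in G}ran(e_\sigma)$.*

*Proof.* By adding one level we can put any $\lambda$ given points into the range of $e_\sigma$. By Lemma 2.1, with bookkeeping for (ii), we can build a run of length $\lambda$ meeting $\lambda$ given dense open sets and take its limit. This gives distributivity, and (0)–(2) follow by density.

There are $\lambda^+$ schemes of height less than $\lambda^+$. By the $\Delta$-system lemma, among any $\lambda^{++}$ conditions there are two, $\sigma$ and $\tau$, with the same scheme and such that $e_\sigma(x)=e_\tau(y)$ implies $x=y$. Add a level with a bijection $e$ onto $ran(e_\sigma)\cup ran(e_\tau)$, and with the maps $e^{-1}\circ e_\sigma$ and $e^{-1}\circ e_\tau$. This is a common extension. $\square$

## 3. The forcing $\mathbb K$

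**In this section we work in $V_1=V[G]$, where $G\subseteq\mathbb S$ is generic. We let $T$ be the set of nodes of the generic scheme, and we order $\{*,0,1\}$ by $*<0$ and $*<1$.**

The patterns will be the levels of a generic function $q:T\to\{*,0,1\}$, where $*$ stands for "undefined".

**Definition.** *A link is a pair $(s,t)$ with $s<_Tt$; it ends at $t$. A strip from $\gamma$ to $c$ is the graph of $h_{\gamma c}$ with a small set of links removed.*

**Definition.** *Let $p=(L,v)$, where $L$ is a set of links and $v$ is a function from a small subset of $T$ to $\{*,0,1\}$. The nodes in $dom(v)$ are marked. We call $s$ a parent of $t$ if $(s,t)\in L$, and an ancestor of $t$ if $s\prec_pt$, where $\prec_p$ is the transitive closure of $L$. We let $p\in\mathbb K$ if:*

(K0) *$L$ is the union of the set of all fixed links, a small number of strips, and a set of links between marked nodes.*

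(K1) *If $t$ is unmarked, then any two parents of $t$ are $\preceq_p$ a single parent of $t$.*

(K2) *If $s\prec_pt$ are marked, then $v(s)\le v(t)$.*

*$\mathbb K$ is ordered by reverse inclusion in both coordinates.*

A condition is determined by $v$ and its non-fixed links. These form a set of size at most $\kappa$, so we may regard conditions as members of $V$. Note that $|\mathbb K|=\lambda^+$.

Let $p\restriction c$ be the condition obtained from $p$ by dropping the values at levels $\ge c$ and the non-fixed links ending at such levels. Put $\mathbb K_c=\{p\restriction c:p\in\mathbb K\}$.

**Lemma 3.1.** *Let $p=(L,v)\in\mathbb K$.*

(0) *The union of a decreasing sequence of fewer than $\kappa$ conditions is a condition.*

(1) *Any node can be marked without changing $L$. If it has no marked ancestor, it can be given the value $*$.*

(2) *Let $g$ be an arrow into $T_c$. There is $p'\le p$, with the same $v$ and no new link ending above level $c$, such that $x\preceq_{p'}g(x)$ for almost all $x$. If $g=h_{\gamma c}$, we can arrange that $p'$ contains a strip from $\gamma$ to $c$, and that this strip contains all new links ending at level $c$.*

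*Proof.* (0) is clear.

(1): By induction on levels, no unmarked node $t$ has marked ancestors with both values $0$ and $1$. Indeed, by (K1) two such ancestors would be $\preceq_p$ one parent of $t$, contradicting either (K2) or the induction hypothesis. So give $t$ the largest value taken by its marked ancestors, or $*$ if there is none.

(2): We use induction on $c$. It suffices to treat $g=h_{\gamma c}$. Let $\gamma^*$ be the largest limit point of $C_c$ that is $\le\gamma$, or $0$ if there is none. Let $\Gamma$ consist of the finitely many points of $C_c\cap[\gamma^*,\gamma]$ and the starting levels of the strips of $p$ to $c$.

By (0), (S1) and the induction hypothesis, we can add links below level $c$ so that the following holds for all $t\in ran(h_{\gamma c})$ outside a small set $E$: for each $\gamma'\in\Gamma$, the node $t_{\gamma'}$, if defined, is comparable with $t_\gamma$. Put also into $E$ every node of $T_c$ that is $\le_T$ a marked node. Then $E$ is still small.

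For $t\in ran(h_{\gamma c})-E$, every parent $t_{\gamma'}$ of $t$ is now comparable with $t_\gamma$. To see this, suppose that $\gamma'\notin\Gamma$, so that $t\notin Z_{\gamma'c}$. If $\gamma'>\gamma$, use (S3). If $\gamma'<\gamma^*$, then $t_{\gamma'}\prec_0t_{\gamma^*}\preceq t_\gamma$ by (S4).

So adding the links $(t_\gamma,t)$ for $t\notin E$ preserves (K1). It preserves (K2) because no marked node acquires a new ancestor. $\square$

**Lemma 3.2.** *Let $p\in\mathbb K$.*

(0) *Suppose that $y\prec_pt$ and no marked $z$ satisfies $y\prec_pz\preceq_pt$. Then every ancestor of $t$ is $\preceq_p$-comparable with $y$.*

(1) *Let $X\subseteq T$ and $u\in T-X$. Suppose that for each loose $z\le_Tu$ outside $X$, the levels of the predecessors of $z$ in $X$ are bounded below the level of $z$. Then there is a small set $Y\subseteq X$ of ancestors of $u$ such that each ancestor of $u$ in $X$ is $\preceq_p$ a member of $Y$.*

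*Proof.* (0): Given $x\prec_pt$, take by (K1) a parent $z$ of $t$ with $x,y\preceq_pz$. If $z\in\{x,y\}$, we are done. Otherwise use induction on the level.

(1): By induction on the level $c$ of $u$, it suffices to find a small set $P$ of parents of $u$ such that each ancestor of $u$ in $X$ is $\preceq_p$ a member of $P$. Put into $P$ the non-fixed parents, which form a small set. If the chain of fixed parents has a small cofinal subset, add that subset.

Otherwise $u$ is loose and $cf(c)=\kappa$. Choose a fixed parent $u_\gamma$ lying above all predecessors of $u$ that are marked or in $X$. By (0), an ancestor in $X$ of any higher fixed parent is an ancestor of $u_\gamma$. So it is enough to add $u_\gamma$ to $P$. $\square$

**Lemma 3.3.** *Let $cf(c)=\lambda$. By marking nodes below level $c$, any condition can be extended to a condition $p$ such that $p\cup r\in\mathbb K$ for every $r\le p\restriction c$ in $\mathbb K_c$.*

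*Proof.* No node of level $c$ is loose. So Lemma 3.2 (1) applies to $X=\bigcup_{b<c}T_b$ and each marked $u\notin X$. Mark the resulting sets $Y$.

Clearly $p\cup r$ satisfies (K0) and (K1). For (K2), only a path from a marked $s\in X$ to a marked $u\notin X$ needs attention. Its last node $y$ in $X$ satisfies $y\preceq_pm\prec_pu$ for some marked $m\in X$. Then $s\preceq_rm$, so the values at $s$, $m$, $u$ are nondecreasing. $\square$

**Proposition 3.4.** *$\mathbb K$ is $\kappa^+$-c.c.*

*Proof.* Suppose that $\mathcal A$ is an antichain of size $\lambda$. Then $\mathcal A\subseteq\mathbb K_\beta$ for some $\beta<\lambda^+$. Extend $\mathcal A$ to a maximal antichain $\mathcal A^*$. Take an elementary submodel $M$ of a large $H(\vartheta)$ such that $|M|=\kappa\subseteq M$, $M$ is closed under small sequences, and $M$ contains the scheme, $\beta$ and $\mathcal A^*$.

We will extend any given member of $\mathbb K_\beta$ to a condition $p$, and find $\bar p\in\mathbb K\cap M$ all of whose extensions in $M$ are compatible with $p$. One such extension lies below a member of $\mathcal A^*\cap M$. This shows that $\mathcal A\subseteq M$, a contradiction.

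Every member of $M$ of size at most $\kappa$ is a subset of $M$. This has the following consequences.

- The fixed parents of a node in $M$ are in $M$.
- If $\gamma,c\in M$, then every link of $h_{\gamma c}$ that is not in $M$ is fixed.
- If $c\in M$ is a limit and $cf(c)\le\kappa$, then $C_c\subseteq M$.

If $c\in M$ and $cf(c)=\lambda$, put $c^\circ=\sup(M\cap c)$. This is a limit point of $C_c$, and $C_{c^\circ}=C_c\cap M$. Each $t\in M\cap T_c$ lies in $Z_{\gamma c}$ for some $\gamma\in C_{c^\circ}$.

*Step 1. Lemma 3.2 (1) applies to $X=M\cap T$ and any $u\notin M$ of level less than $\beta$.*

Suppose that $z\notin M$ is a loose node of level $b<\beta$ with predecessors in $M$ at cofinally many levels below $b$. Let $c$ be the least ordinal in $M$ with $c\ge b$. Either $c=b$, or $cf(c)=\lambda$ and $b=c^\circ$. In both cases $C_b\subseteq M$.

Pick $\gamma\in C_b$ such that $z_\gamma$ is defined. Then $z_\gamma$ is the predecessor at level $\gamma$ of a node in $M$. So $z_\gamma$ and $t=h_{\gamma c}(z_\gamma)$ are in $M$. If $c=b$, then $z=t\in M$. Otherwise $z=t_{c^\circ}$, and $z$ is not loose by (S4). Both cases are contradictory.

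*Step 2. The choice of $p=(L,v)$.*

Let $a$ be the set of all $c\in M$ of cofinality $\lambda$ such that our condition has a strip to $c$. Using Lemma 3.1 (2), we arrange that it has a strip from $c^\circ$ to $c$ for each $c\in a$. Treating $c$ may add ordinals below $c$ to $a$. If $\kappa=\omega$, always treat the largest untreated ordinal, so that the process stops. If $\kappa>\omega$, repeat it $\omega$ times.

For $c\in a$ and $t\in M\cap T_c$, put $t^\circ=t_{c^\circ}$. We now mark more nodes, without adding links, so that:

(a) If $c\in a$ and $t\in M\cap T_c$ is unmarked, then $t^\circ$ is a parent of $t$, and no marked node is $\ge_Tt^\circ$.

(b) Every non-fixed parent of a marked node is marked.

(c) If $u\notin M$ is marked, then each ancestor of $u$ in $M$ is $\preceq_p$ a marked ancestor of $u$ in $M$.

To get (a), first mark the small set of $t$ such that $t^\circ$ is not a parent of $t$. Then mark every $t$ such that $t^\circ$ is $\le_T$ a node marked so far. This suffices, because $t^\circ\le_Tt_1$ implies $t^\circ\le_Tt_1^\circ$ whenever $t_1^\circ$ is defined.

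To get (b) and (c), use Step 1 and close off. Each marked node requires only a small set of its predecessors to be marked. So the closure is small, by induction on levels, and (a) is preserved.

Let $W$ be the set of unmarked nodes in $M$ whose level is in $a$. For the other unmarked $t\in M$, put $t^\circ=t$. By (a) and Lemma 3.2 (0), every unmarked $t\in M$ has the following property.

$(\ast)$ The node $t^\circ$ is unmarked and all its parents are in $M$. If $y\prec_pt$, then either $y$ is $\preceq_p$ a parent of $t^\circ$, or else $t\in W$ and $t^\circ\preceq_py$. In the second case $y$ is unmarked and outside $M$.

*Step 3. The condition $\bar p$.*

Let $\bar p=(\bar L,v\restriction M)$, where $\bar L$ consists of:

- the fixed links;
- the pairs $s\prec_pt$ of marked nodes in $M$;
- the pairs $(s,t)$ where $t\in M$ is unmarked and $s$ is a parent of $t^\circ$.

By (S4), a fixed link ending at $t^\circ$ contributes a fixed link of the third kind. A strip of $p$ contributes either nothing, or almost all of $h_{\gamma c}\cap M$ for some $\gamma,c\in M$. Up to fixed links, the latter is a strip belonging to $M$. Hence $\bar p\in M$, and $\bar p$ satisfies (K0).

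We claim that $\prec_{\bar p}$ and $\prec_p$ agree on $M$. Links of $\bar L$ that end in $M$ start in $M$ and belong to $\prec_p$. Conversely, let $s\prec_pt$ with $s,t\in M$. By induction on the level of $t$, it suffices to find a $\bar p$-parent $m$ of $t$ with $s\preceq_pm$. If $t$ is unmarked, use $(\ast)$. If $t$ is marked, take a $p$-parent $z$ of $t$ with $s\preceq_pz$. Then either $z$ is a fixed parent, or $z$ is marked by (b). So we can take $m=z$ if $z\in M$, and use (c) otherwise.

By the claim and $(\ast)$, (K1) and (K2) hold for $\bar p$ on $M$. By elementarity, $\bar p\in\mathbb K$.

*Step 4. Amalgamation.*

Let $p'=(L',v')\le\bar p$ be in $M$. Define $p''=(L'',v\cup v')$, where
$$L''=L\cup L'\cup\{(s,t^\circ):t\in W-dom(v')\text{ and }(s,t)\in L'\}.$$
We say that the links of the last kind are *lowered*. Every link in $L''-L$ starts in $M$, and every link in $L'-L$ also ends in $M$. We check that $p''\in\mathbb K$.

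Up to fixed links, a strip of $p'$ from $\gamma$ to $c\in a$ lowers to a strip from $\gamma$ to $c^\circ$. So (K0) holds.

For (K1), let $t\in M$ be unmarked in $p''$. The $p''$-parents of $t^\circ$ are exactly the $p'$-parents of $t$, so (K1) holds at $t^\circ$. If $t\in W$, each $p'$-parent of $t$ is $\prec_{p''}t^\circ$, and $t^\circ$ is a $p$-parent of $t$. So (K1) also holds at $t$. All other unmarked nodes have the same parents as in $p$.

Next we show that $s\prec_{p''}t$ implies $s\prec_{p'}t$ for $s,t\in M$. We may assume that a path from $s$ to $t$ has no interior node in $M$. If it lies in $L$, or is a single link of $L'$, we are done. Otherwise it begins with a lowered link $(s,t_1^\circ)$, and $t_1^\circ\prec_pt$. Let $m$ be the lowest node in $M$ with $t_1^\circ\prec_pm\preceq_pt$. By (a), $m$ is unmarked in $p$. By $(\ast)$ and minimality, $m\in W$ and $m^\circ\preceq_pt_1^\circ\prec_pm$. Hence $t_1$ and $m$ have the same level, so $t_1^\circ=m^\circ$ and $t_1=m$. Thus $s\prec_{p'}t_1\preceq_{p'}t$.

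For (K2), consider a path in $L''$ from $s$ to $u$, both marked in $p''$. If it avoids $M$, it lies in $L$, and we are done. Otherwise let $x$ and $y$ be its first and last nodes in $M$.

If $s\in M$, put $m=s$. If not, then $s\prec_px$, and we let $m$ be the lowest node in $M$ with $s\prec_pm\preceq_px$. By $(\ast)$, $m$ is marked in $p$.

If $u\in M$, put $n=u$. If not, then by (a) the path from $y$ to $u$ has no lowered link. So (c) gives a marked $n\in M$ with $y\preceq_pn\prec_pu$.

Now $m\preceq_{p''}n$, and so $m\preceq_{p'}n$. The values at $s,m,n,u$ are therefore nondecreasing. Thus $p''$ is a common extension of $p$ and $p'$. $\square$

## 4. The forcing $\mathbb Q$

**In this section $V_2$ is a $\mathbb K$-generic extension of $V_1$, and $q:T\to\{*,0,1\}$ is the generic function.**

By Section 3, $V_2$ has the same cofinalities and small sequences as $V$, and it satisfies $2^\lambda=\lambda^+$. Also $q(s)\le q(t)$ whenever $s\prec_pt$ for some $p$ in the generic filter.

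We identify a partial function from $\Lambda$ to $2$ with the total function that takes the value $*$ off its domain. We write $u\subseteq^*u'$ if $u(\alpha)\le u'(\alpha)$ for almost all $\alpha$. The result of overwriting $u$ by a function $w$ is denoted by $u[w]$.

**Definition.** *For $\sigma\in G$, let $u_\sigma=q\circ e_\sigma^{-1}$ on $ran(e_\sigma)$, with the value $*$ elsewhere. $\mathbb Q$ is the set of partial functions $u$ from $\Lambda$ to $2$ such that $u\subseteq^*u_\sigma$ for some $\sigma\in G$. It is ordered by reverse inclusion.*

**Lemma 4.1.** *$\mathbb Q$ is closed under unions of small chains and is $\lambda^{++}$-c.c. It adds $\chi$ distinct subsets of $\kappa$.*

*Proof.* If $\tau\le\sigma$ are in $G$, then $u_\sigma\subseteq^*u_\tau$ by Lemma 3.1 (2). With Lemma 2.2 (1), this gives closure. It also shows that two conditions that agree on their common domain are compatible. So the chain condition follows from the $\Delta$-system lemma.

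Links preserve labels. Hence a node whose label differs from those of all marked nodes can be given the value $*$. By density in $\mathbb K$, for $\sigma\in G$ and distinct $\alpha,\alpha'<\chi$ there are $\kappa$ many $i$ with $u_\sigma(\alpha,i)=u_\sigma(\alpha',i)=*$. So any $u\in\mathbb Q$ can be extended to take different values at $(\alpha,i)$ and $(\alpha',i)$ for some $i$. $\square$

The next lemma is the reason for adding the scheme generically.

**Lemma 4.2.** *In $V_2$, let $D_\zeta$, $\zeta<\lambda$, be dense open subsets of $\mathbb Q$, and let $\sigma\in G$. Then there is $\tau\le\sigma$ in $G$ with the following property. For each $\zeta<\lambda$, every small subset of $ran(e_\tau)$ is included in a small set $F$ such that $u_\tau[s]\in D_\zeta$ for all $s:F\to2$.*

*Proof.* Fix names for the $D_\zeta$. In $V$ we build a run $\langle(\sigma_\xi,Z_\xi):\xi<\lambda\rangle$ starting with an arbitrary condition, and we show that its limit $\tau$ forces the property. Write $u_\xi$ for $u_{\sigma_\xi}$, and put $c=c_\tau$. We want $\tau$ to force the following.

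$(\ast\ast)$ For all $\zeta\le\xi<\lambda$ and all small $F\subseteq Z_\xi$, there is a maximal antichain of $\mathbb K$, included in $\mathbb K_c$, such that for each of its members $r$ there is a small partial function $w$ from $Z_{\xi+1}$ to $\{*,0,1\}$ with
$$r\Vdash\text{“}u'=u_{\xi+1}[w]\text{ extends }u_\xi\restriction(\Lambda-F),\text{ and }u'[s]\in D_\zeta\text{ for all }s:F\to2\text{”}.$$

At stage $\xi$ we have $(\sigma_\xi,Z_\xi)$ and an auxiliary condition $\sigma'_\xi\le\sigma_\xi$. At $0$ and at limits, $\sigma'_\xi=\sigma_\xi$. Pass for a moment to an extension with $\sigma'_\xi\in G$.

There are at most $\kappa$ pairs $(\zeta,F)$ to consider. For each of them, $2^{|F|}<\kappa$. Treating the functions $s$ one at a time, we find in $V_2$ a condition $u''\supseteq u_\xi\restriction(\Lambda-F)$, undefined on $F$, with $u''\cup s\in D_\zeta$ for all $s:F\to2$.

By Proposition 3.4 and Lemma 2.2, there is a single $\sigma_{\xi+1}\le\sigma'_\xi$ in $G$, with a higher top level, such that $\mathbb K$ forces $u''\subseteq^*u_{\xi+1}$ and $dom(u'')\subseteq ran(e_{\xi+1})$ for all these $u''$. Then $u'=u_{\xi+1}[u''\restriction dom(u'')]$ differs from $u_{\xi+1}$ on a small set. For each pair, choose a maximal antichain of $\mathbb K$ deciding this set and the values $w$ of $u'$ on it.

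All these data have size at most $\kappa$, so they lie in $V$. Choose $\sigma'_{\xi+1}\le\sigma_{\xi+1}$ that forces their properties and whose top level is above all levels used in the antichains. Back in $V$, choose $Z_{\xi+1}$ by Lemma 2.1 (1), so that it includes the domains of all the functions $w$ and meets the bookkeeping requirement. This gives $(\ast\ast)$.

Now work in $V_1$ with $\tau\in G$, and identify $T_c$ with $ran(e_\tau)$. Write $t_\xi$ for $t_{c_\xi}$. Thus $u_\tau(t)=q(t)$, and $u_\xi(t)=q(t_\xi)$ when $t_\xi$ is defined. Fix $p\in\mathbb K$, $\zeta<\lambda$ and a small $F_0\subseteq T_c$. We will find a small $F\supseteq F_0$ and an extension of $p$ forcing that $F$ works for $\zeta$.

Enlarge $F_0$ so that it contains all nodes of $T_c$ that are $\le_T$ a marked node. Choose $\xi\ge\zeta$ such that $F_0\subseteq Z_\xi$ and all strips of $p$ to $c$ start below $c_\xi$. By Lemma 3.1 (2), add to $p$ a strip from $c_\xi$ to $c$. Let
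$$F=F_0\cup\{t\in Z_\xi:t_\xi\text{ is not a parent of }t\}.$$
This is a small subset of $Z_\xi$. If $t\in Z_{\xi+1}-F$, then $t$ has no parent above level $c_\xi$. So by (K1), either $t_\xi$ is the largest ancestor of $t$, or $t_\xi$ is undefined and $t$ has no ancestors.

Extend $p$ as in Lemma 3.3. Take $r\le p\restriction c$ in $\mathbb K_c$ below a member of the antichain for $(\xi,\zeta,F)$, and let $w$ and $u'$ correspond to that member. By Lemma 3.1 and (S3), we can extend $r$ in $\mathbb K_c$ and find a small set $B$ with $dom(w)\subseteq B\subseteq Z_{\xi+1}$ such that:

- for $t\notin B$, we have $t_\xi\prec_rt_{\xi+1}$ whenever $t_\xi$ is defined;
- for $t\in B$, the nodes $t_{\xi+1}$ and, if defined, $t_\xi$ are marked.

Then $r$ decides $u'(t)$ for all $t\in B$. Extend the condition $p\cup r$ in two ways. Mark each $t\in B-F$ with the value $u'(t)$, and add the strip of all links $(t_{\xi+1},t)$ with $t\notin B\cup F$.

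The result satisfies (K1). Indeed, a new link ends at some $t\in Z_{\xi+1}-(B\cup F)$, and $t_{\xi+1}$ lies above all former ancestors of $t$. It also satisfies (K2). No previously marked node is $\ge_T$ a node of $T_c-F$, and $r$ forces $u_\xi(t)\le u'(t)$ for $t\in B-F$.

This condition forces that $u_\tau$ extends $u'\restriction(\Lambda-F)$. Hence it forces $u_\tau[s]\in D_\zeta$ for all $s:F\to2$. $\square$

**Proposition 4.3.** *Assume GCH. Let $\kappa$ be $\omega$ or strongly inaccessible, let $\lambda=\kappa^+$, and let $cf(\chi)>\lambda^+$. Then there is a cofinality-preserving forcing extension, with no new sequences of length less than $\kappa$, in which*
$$\mathfrak d^\lambda_{\kappa,\lambda}=\lambda^+\quad\text{and}\quad2^\kappa=2^\lambda=\chi.$$

*Proof.* We force with $\mathbb Q$ over $V_2$. Let $u^0\in\mathbb Q$, and let $\dot f$ be a name for a function from $\lambda$ to $V_2$. Let $D_\zeta$ be the set of conditions deciding $\dot f(\zeta)$. Take $\tau$ as in Lemma 4.2, strong enough that $u^0\subseteq^*u_\tau$ and $dom(u^0)\subseteq ran(e_\tau)$.

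The condition $u=u_\tau[u^0\restriction dom(u^0)]$ extends $u^0$, and it differs from $u_\tau$ on a small set $F_0\subseteq ran(e_\tau)$. For each $\zeta$, choose $F_\zeta\supseteq F_0$ as in the lemma. The conditions $u_\tau[s]$, $s:F_\zeta\to2$, are predense below $u$, and each of them decides $\dot f(\zeta)$. There are fewer than $\kappa$ of them.

Hence for every $f:\lambda\to V_2$ in the extension there is $g\in V_2$ such that each $g(\zeta)$ is a small set containing $f(\zeta)$. In particular, $\lambda$ and $\lambda^+$ remain regular. The other cofinalities are preserved by Lemma 4.1.

No small sets of ordinals are added. So $({}^\lambda P_\kappa(\lambda))^{V_2}$, which has size $\lambda^+$, is cofinal in the ${}^\lambda P_\kappa(\lambda)$ of the extension. By Lemma 1.1 (0), $\mathfrak d^\lambda_{\kappa,\lambda}=\lambda^+$.

Lemma 4.1 gives $2^\kappa\ge\chi$. Each of $\mathbb S$, $\mathbb K$ and $\mathbb Q$ is $\lambda^{++}$-c.c. and has size at most $\chi$, and $\chi^{\lambda^+}=\chi$ in $V$. Counting nice names gives $2^\lambda\le\chi$. $\square$

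**Corollary 4.4.** *If ZFC is consistent, then so is ZFC together with $\mathfrak d^{\omega_1}_\omega=\aleph_2$ and $2^{\aleph_0}=2^{\aleph_1}=\aleph_3$. Here $\aleph_3$ can be replaced by any cardinal of cofinality greater than $\aleph_2$.*

*Proof.* Apply Proposition 4.3 with $\kappa=\omega$, and use Lemma 1.1 (0) and (1). $\square$

By the result of Jech and Prikry quoted in the introduction, $\aleph_3$ is the least possible value of the continuum in a model of $\mathfrak d^{\omega_1}_\omega<2^{\aleph_1}$.

## 5. $cof(J)$

**In this section $\kappa$ is regular and uncountable, $\lambda\ge\kappa$ is a cardinal, $\delta$ is an ordinal with $\kappa\le\delta\le\lambda$, and $\theta$ is a cardinal with $2\le\theta\le\kappa$. We assume that $P_\kappa(\lambda)$ carries a $[\delta]^{<\theta}$-normal ideal, and we let $J=NS^{[\delta]^{<\theta}}_{\kappa,\lambda}$ be the least one.**

Put $\bar\theta=\nu$ if $\theta=\kappa=\nu^+$, and $\bar\theta=\theta$ otherwise. Let $\mu=|P_{\bar\theta}(\delta)|$.

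**Lemma 5.1.** ([MPS, Proposition 9.2]) *$cof(J|A)=\mathfrak d^\mu_{\kappa,\lambda}$ for every $A\in J^+$.*

**Proposition 5.2.** *Let $A\in J^+$.*

(0) *If $2^\kappa\le\lambda\cdot\mu^+$, then $cof(J|A)=\lambda^\mu$.*

(1) *Otherwise, $cof(J|A)\cdot u(\mu^+,2^\kappa)=\lambda^\mu$.*

*Proof.* By Lemma 5.1 and Corollary 1.6. $\square$

**Corollary 5.3.** *If $2^\kappa\le\lambda^+$, then $cof(NS_{\kappa,\lambda}|A)=2^\lambda$ for every stationary $A\subseteq P_\kappa(\lambda)$.*

*Proof.* Take $\delta=\lambda$ and $\theta=2$. $\square$

We finish by showing that $\lambda^+$ cannot be replaced by $\lambda^{++}$ in Corollary 5.3. Part (0) below is essentially known (see [MPS, Proposition 8.10] and [B]), but it relies on making $2^{<\kappa}$ larger than $\lambda$.

**Proposition 5.4.** *Assume GCH.*

(0) *After adding $\lambda^{++}$ Cohen reals, $cof(NS_{\kappa,\lambda})=\lambda^+$ and $2^\kappa=2^\lambda=\lambda^{++}$.*

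(1) *If $\kappa$ is inaccessible and $\lambda=\kappa^+$, then the same equalities hold in an extension in which $\kappa$ is still inaccessible.*

(2) *If moreover $\rho<\kappa$ is regular, then they hold in an extension in which $\kappa=\rho^+=2^\rho$.*

*Proof.* (0): By Lemmas 1.1 and 5.1.

(1): By Proposition 4.3 with $\chi=\lambda^{++}$, and Lemma 5.1.

(2): Force over the model of (1) with the Lévy collapse $Coll(\rho,{<}\kappa)$. This forcing is $\kappa$-c.c. and has size $\kappa$. Now use Lemmas 1.1 and 5.1. $\square$

For example, relative to an inaccessible cardinal it is consistent that CH holds and
$$cof(NS_{\omega_1,\omega_2})=\aleph_3<2^{\aleph_1}=2^{\aleph_2}=\aleph_4.$$
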